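\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\dep}{dep}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fF}{\mathfrak{F}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title{Independent random $\ell$-gonal groups are not quasi-isometric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two independent random groups in the binomial $\ell$-gonal model are asymptotically almost surely not quasi-isometric, at any density $d=\alpha/\ell$ with $\alpha>2$ and $\ell$ large in terms of $\alpha$. Indeed every quasi-isometry class has vanishing probability, even though the boundaries of these groups are all Menger sponges. The reason is that, with $m$ generators, adding just $m^{1+\epsilon}$ random relators strictly increases the conformal dimension of the boundary.

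The proof uses $\ell^q$-cohomology, and an argument inspired by work of Dal'bo--Otal--Peign\'e on critical exponents.
\end{abstract}

\maketitle

\section{Introduction}
Random groups tend to look alike. In the $\ell$-gonal model, Clement and Mackay~\cite{CM} prove that at each density $\frac1\ell<d<\frac12$ a random group has property FA and has a Menger sponge as its boundary. So the topology of the boundary cannot tell two such groups apart. Which quasi-isometry types occur among random groups, and what distinguishes them, is a long-standing question; see \cite[\S9.B]{Gro} and \cite[\S IV.b]{Oll}. Earlier results compare upper and lower estimates for an invariant, and so they only separate groups whose parameters are far apart. In this paper we separate two groups drawn from \emph{the same} distribution.

\subsection{Main results}
We work in the model of \cite{CM}, a binomial version of that of \cite{ARD}.

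\begin{definition}
A random group in $\cM(m,\ell,p)$ has generating set $S=\{s_1,\dots,s_m\}$, and each cyclically reduced word of length $\ell$ is a relator with probability $p$, independently of the others. \emph{Density $d$} means $p=m^{\ell(d-1)}$. An event holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $m\to\infty$ with $\ell$ fixed.
\end{definition}

\begin{theorem}\label{thm-main}
Given $2<\alpha\le\beta$, there exist $\ell_0$ and $c>0$ so that the following holds for each $\ell\ge\ell_0$ and all large $m$. If $m^{\alpha-\ell}\le p\le m^{\beta-\ell}$, then for every finitely generated group $H$,
\[
\mathbb P\big(G\in\cM(m,\ell,p)\text{ is quasi-isometric to }H\big)\le m^{-c}.
\]
In particular, two independent random groups in $\cM(m,\ell,p)$ are a.a.s.\ not quasi-isometric.
\end{theorem}

The group $H$ is allowed to depend on $m$ and $p$. Write $\Confdim\partial G$ for the Ahlfors regular conformal dimension of the boundary of a hyperbolic group $G$.

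\begin{corollary}\label{cor-boundary}
For $\ell$ and $p$ as in Theorem~\ref{thm-main}, a.a.s.\ the boundaries of two independent random groups are homeomorphic, but have different conformal dimensions and so are not quasisymmetric.
\end{corollary}

These results come from a monotonicity theorem. For a finitely generated group $G$ and a function $F:G\to\R$, let $dF$ be its differential on the edges of a Cayley graph. Set
\[
\ell^qH^1(G)=\{F: dF\in\ell^q\}/(\ell^q(G)+\R),\qquad
\kappa(G)=\inf\{q\ge1:\ell^qH^1(G)\ne0\}.
\]
The number $\kappa(G)$ is a quasi-isometry invariant \cite[\S8]{Gro}, \cite{BP}.

Let $r_1,r_2,\dots$ be independent uniformly random cyclically reduced words of length $\ell$, and let $G_N=\langle S\mid r_1,\dots,r_N\rangle$.

\begin{theorem}\label{thm-monotone}
Given an integer $A\ge3$ and $0<\epsilon<1$, there exists $\ell_0$ so that the following holds for each $\ell\ge\ell_0$ and all large $m$. Let $m^{2+\epsilon}\le N\le m^A$ and $N'=\lceil m^{1+\epsilon/4}\rceil$. Then with probability at least $1-m^{-2A}$,
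\[
\kappa(G_N)\le\Confdim\partial G_N<\kappa(G_{N+N'})\le\Confdim\partial G_{N+N'},
\]
and the first two of these numbers lie between $\frac{\log(N/m)}{\log(10\ell)}$ and $\frac{\log (N/m)}{\log(\ell/120A)}$.
\end{theorem}

In $\cM(m,\ell,p)$ the number of relators fluctuates by about $\sqrt N$, which is much larger than $N'$. This is why Theorem~\ref{thm-monotone} implies Theorem~\ref{thm-main}.

\subsection{Further context and remarks}
Mackay \cite{Mac12,Mac16} estimated the conformal dimension of random groups in Gromov's density model at low densities, and deduced that they pass through infinitely many quasi-isometry classes as the relator length grows. Bounds at higher densities and in related models are due to Frost~\cite{Fro}, Dru\c{t}u--Mackay~\cite{DM}, Oppenheim~\cite{Opp} and Orlef--Odrzyg\'o\'zd\'z~\cite{OO}. At best these determine the conformal dimension up to a multiplicative constant. Exact values are known in very symmetric examples, such as Bourdon's buildings~\cite{Bou}. To our knowledge, it was not known in any of these random models whether two independent samples are quasi-isometric.

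We do not compute the conformal dimension precisely either. The increase in Theorem~\ref{thm-monotone} is far smaller than the gap between our two bounds. Instead we work at an exponent $q$ just above $\Confdim\partial G_N$, where $\ell^q$-cocycles exist but have large norm. This largeness is certified by a dual object which is independent of the new relators, and hence hardly meets them. The certificate therefore survives in $G_{N+N'}$. There a cocycle must also enter the new faces, and it pays the large cost again behind them. This forces it to vanish.

The last step is modelled on the proof by Dal'bo--Otal--Peign\'e~\cite{DOP} that divergence gives a gap between critical exponents. Building cocycles by spreading them across faces follows \cite{BK15,Mac16}. The openness argument in Proposition~\ref{prop-exponent} is an analogue of the submultiplicativity of combinatorial modulus~\cite{BK13}. Passing from monotonicity to anti-concentration is in the spirit of Erd\H{o}s~\cite{Erd}.

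Our methods have limits. They need $d\ell>2$, with $\ell$ large in terms of $d\ell$, and they do not cover Gromov's density model. They also do not separate two groups conditioned to have exactly the same number of relators.

\subsection*{Outline of paper}
Sections~\ref{sec-random} and~\ref{sec-geometry} contain the probabilistic and geometric preliminaries. Lower and upper bounds on $\kappa$ are found in Sections~\ref{sec-average} and~\ref{sec-solutions} respectively. Theorem~\ref{thm-monotone} is proved in Section~\ref{sec-adding}, and Theorem~\ref{thm-main} and Corollary~\ref{cor-boundary} in Section~\ref{sec-qi}.

\section{Random relators}\label{sec-random}
Fix $A,\epsilon,N,N'$ as in Theorem~\ref{thm-monotone}. Call $r_1,\dots,r_N$ the \emph{old} relators and the next $N'$ words the \emph{new} relators. Let $X$ and $X'$ be the Cayley complexes of $G=G_N$ and $G'=G_{N+N'}$, with the natural map $\pi:X\to X'$. A face is old or new according to its relator. Put
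\[
D=N/m,\qquad D'=m^{\epsilon/4},\qquad P=6A,\qquad B=10P,\qquad h=\ell^{3/4}.
\]

Constants $C,c>0$ depend only on $A$ and $\epsilon$, while $C_\ell,c_\ell>0$ may also depend on $\ell$. We write $\vartheta$ for any quantity bounded by $C\ell^{-c}$. All of these may change from line to line. We take $\ell$ large in terms of $A$ and $\epsilon$, and then $m$ large in terms of $\ell$.

For an exponent $q$, let $q'$ be the conjugate exponent and let $L=D^{1/q}$. Define $q_0<q_1$ by $L=10\ell$ and $L=\ell/2B$ respectively. Unless stated otherwise, $q\in[q_0,q_1]$. As $m^{1+\epsilon}\le D\le m^A$, the exponent $q$ is comparable to $\log m/\log\ell$. We often use the consequences
\begin{equation}\label{eq-roots}
(C_\ell\log m)^{1/q}\to1\ \text{ as }m\to\infty,\qquad m^{-\epsilon/(4q)}\le\vartheta,\qquad C^q\le m^{\epsilon/2}.
\end{equation}

\begin{lemma}\label{lem-random}
With probability at least $1-m^{-3A}$ the following hold.
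\begin{enumerate}
\item No word of length $P+1$ occurs twice among the cyclic words $r_1^{\pm1},\dots,r_{N+N'}^{\pm1}$.
\item Any two edges at a vertex lie in $(1+o(1))\ell D/2m$ common old faces, uniformly. So each edge lies in $(1+o(1))\ell D$ old faces.
\item In $X'$, each edge lies in at least $2D'$ new faces, and any two edges at a vertex lie in at most $\ell\log m$ common new faces.
\item Let $s\in S$, $S_0\subset S$ and $\sigma=|S_0|/m$. At most $C_\ell D\sigma^{\ell/3}+3m$ old relators contain $s^{\pm1}$ and at least $\ell/3$ other letters from $S_0^{\pm}$. At least $c_\ell D\sigma^{\ell}-12m$ old relators consist of $s$ followed by letters from $S_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) there are $O(\ell^2m^{2A})$ pairs of positions. Agreement at a given pair determines $P+1$ letters from earlier ones, so it has probability $O(m^{-P-1})$.

By (1) the presentations are $C'(1/6)$, so faces are embedded, and (2) and (3) amount to counting occurrences of words of length one or two. Each count is a sum of independent variables with values in $[0,2\ell]$. The three means are $(1+o(1))\ell D/2m\ge m^\epsilon$, at least $\ell D'$, and at most $C_\ell m^{\epsilon/4-1}$. Chernoff's bounds give failure probabilities smaller than any power of $m$.

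The counts in (4) are binomial, with means at most $C_\ell D\sigma^{\ell/3}$ and at least $c_\ell D\sigma^\ell$. A binomial variable with mean $\mu$ lies in $[\mu/2-12m,\,6\mu+3m]$ with probability at least $1-2^{1-3m}$, and there are $m2^m$ pairs $(s,S_0)$.
\end{proof}

We assume these conclusions from now on. In particular $G$ and $G'$ are hyperbolic.

Edges are oriented by the generators, and faces by the relators. For a function $f$ on edges, $\delta f(t)$ is the signed sum of $f$ around the face $t$. A \emph{cocycle} is a function $u$ on edges with $\delta u=0$; equivalently $u=dF$. All norms are $\ell^q$-norms unless marked otherwise. We write $\|u\|_\cE$ for the norm on a set $\cE$ of edges or faces. For a set $V$ of vertices, $\|u\|_V$ is the norm on the edges having both endpoints in $V$.

\section{Faces and geodesics}\label{sec-geometry}
This section applies to both $X$ and $X'$. Pieces have length at most $P$. Distinct faces meet in a connected set, so they share at most $P$ edges; see \cite{MW,Wis}. A \emph{shell} of a disc diagram is a face whose boundary is an \emph{outer path} in the boundary of the diagram, followed by at most three pieces.

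\begin{theorem}[{McCammond--Wise \cite[Theorem 9.4]{MW}}]\label{thm-MW}
A reduced disc diagram over a $C(6)$ complex is a single vertex, a single face, or a ladder with a shell or spur at each end, or else it has at least three shells or spurs.
\end{theorem}

\begin{lemma}[{cf.\ \cite{Str}}]\label{lem-bigon}
Let $\gamma,\gamma'$ be reduced paths with the same endpoints, neither containing more than $\ell/2+1$ consecutive edges of a face. Then they bound a diagram in which each face has at least $\ell/4$ consecutive edges on $\gamma$. If their last edges differ, then some face contains the last edge of $\gamma'$ and the last $\ell/4$ edges of $\gamma$.
\end{lemma}
\begin{proof}
In a diagram of least area, each spur or shell must contain one of the two common endpoints, as its tip or inside its outer path. So the diagram is a vertex, a face, or a ladder running between these points. Each face has at most $2P$ interior edges and at most $\ell/2+1$ edges on $\gamma'$, and its remaining edges form a subpath of $\gamma$. For the final claim take the last cell of the ladder.
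\end{proof}

Our main geometric tool measures how far a geodesic runs along a given face. Write $d$ for the word metric, and $|\gamma\cap t|$ for the number of edges of a path $\gamma$ in a face $t$.

\begin{lemma}\label{lem-depth}
Faces are convex. To each face $t$ one can equivariantly associate a metric $d_t\le d$ on the vertices, equal to $d$ on $t$, so that:
\begin{enumerate}
\item $\big|d_t(x,y)-|\gamma\cap t|\big|\le B$ for every $d$-geodesic $\gamma$ from $x$ to $y$;
\item each face $t'\neq t$ has $d_t$-diameter at most $B\,2^{-d(t,t')/\ell}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first claim that a simple path $\gamma$ with endpoints on $t$ either lies in $t$, or contains $\ell-4P$ consecutive edges of a face $t'\ne t$. We may suppose that $\gamma$ is non-trivial and has no edge in $t$. Close it up with a reduced path $\alpha$ in $t$, choosing $\alpha$ and a diagram so as to minimise area. There are no spurs. A shell mapping to $t$ could be removed by changing $\alpha$, so there is none. Hence the diagram is a single face $t'\ne t$, or it has two shells, one of which has an outer path meeting $\gamma$ in a single subpath. This face has at most $P$ edges in $t$, and the claim follows. Convexity is a special case.

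Give the edges of $t$ length $1$, and give any other edge $e$ length $\frac{2P}{\ell}2^{-d(e,t)/\ell}$. Let $d_t$ be the resulting path metric. For a face $t'\ne t$ put $\omega=\frac{2P}\ell2^{-d(t,t')/\ell}$. The edges of $t'$ not in $t$ have lengths in $[\omega/\sqrt2,\omega]$, and those in $t$ have total length at most $\ell\omega/2$. This gives (2).

It also shows that replacing $\ell-4P$ consecutive edges of $t'$ by the complementary arc shortens a path in both metrics. By the claim, such replacements and the removal of loops turn any path with endpoints on $t$ into an arc of $t$. So $d_t=d$ on $t$.

A geodesic has at most $(2j+1)\ell$ edges at distance less than $j\ell$ from $t$. So its edges outside $t$ have total length at most $2P\sum_{j\ge1}(2j+1)2^{-j}=B$. This gives the upper bound on $d_t(x,y)$ in (1). For the lower bound, apply the triangle inequality at the first and last vertices of $\gamma$ in $t$.
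\end{proof}

We use the following consequence of (1) repeatedly:
\begin{equation}\label{eq-mono}
y\text{ lies on a geodesic from }o\text{ to }x\quad\Longrightarrow\quad d_t(o,x)\ge d_t(o,y)-2B.
\end{equation}

\section{Averaging over faces}\label{sec-average}
Here too we work in either $X$ or $X'$. Fix a vertex $o$, and write $|x|=d(o,x)$ and $\dep_t(x)=d_t(o,x)$. If $y$ lies on a geodesic from $o$ to $x$, we call $y$ an \emph{ancestor} of $x$, and $x$ a \emph{descendant} of $y$; we allow $x=y$. A path is \emph{outward} if $|\cdot|$ increases at each step.

\begin{definition}
An edge is \emph{special at} its endpoint $v$ if it is not outward from $v$, or if it lies in a face $t$ with $\dep_t(v)>2B$. It is \emph{special} if it is special at both endpoints. A face $t$ containing an edge $e$ is \emph{clean for $e$} if, at each endpoint $v$ of $e$, the other edge of $t$ is not special at $v$.
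\end{definition}

\begin{lemma}\label{lem-clean}
\begin{enumerate}
\item A vertex $v$ lies in at most one face $t$ with $\dep_t(v)>2B$, and at most two edges are special at $v$.
\item Let $t$ be clean for $e$. Then $\dep_t\le2B$ at the endpoints of $e$, and the two arcs of $t$ leaving $e$ are outward for at least $\ell/5$ steps. Any geodesic from $o$ which meets $t$ enters it within $3B$ of $e$. Every vertex of $t$, and every vertex with $\dep_t>B$, descends from an endpoint of $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a geodesic $\gamma$ from $o$ to $v$. A face as in (1) contains the last $P+1$ edges of $\gamma$, by Lemma~\ref{lem-depth}, so it is unique. By Lemma~\ref{lem-bigon}, any non-outward edge at $v$ other than the last edge of $\gamma$ lies in such a face. This proves (1).

The first claim in (2) holds by definition. Suppose the arc leaving $e$ at $v$ is outward for $j$ steps but not for $j+1$, where $1\le j\le\ell/5$. Apply Lemma~\ref{lem-bigon} to $\gamma$ followed by these $j$ steps. We get a face containing the first edge of the arc and the last $\ell/20$ edges of $\gamma$. So that edge is special at $v$, a contradiction.

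Finally, the point $y$ where a geodesic from $o$ enters $t$ has $\dep_t(y)\le B$. So $y$ is within $3B$ of $e$ along $t$, and therefore descends from an endpoint of $e$. The last claim follows.
\end{proof}

Call $u=dF$ \emph{balanced} if at each vertex $v$, the value $F(v)$ is the mean of $F$ over the neighbours joined to $v$ by edges not special at $v$.

\begin{lemma}\label{lem-balanced}
If every balanced cocycle in $\ell^q$ is zero, then $\ell^rH^1=0$ for all $1\le r\le q$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the averaging operator above. Each vertex is reached by at most two outward edges, so $\|\mathcal P\|_{\ell^r\to\ell^r}\le(m-1)^{-1/r}<1$. If $dF\in\ell^r$, then $\bar F=F+\sum_{n\ge0}\mathcal P^n(\mathcal PF-F)$ satisfies $\bar F-F\in\ell^r$. The cocycle $d\bar F\in\ell^r\subset\ell^q$ is balanced, so $\bar F$ is constant.
\end{proof}

Let $\cE$ be a set of edges, and suppose each $e\in\cE$ is given a family $\cF_e$ of at least $n$ faces which are clean for $e$. Suppose any two edges at a vertex lie in at most $\nu$ common faces of $\bigcup\cF_e$. For $1\le j\le\ell/2$, let $M_ju(e)$ be the average over $t\in\cF_e$ of the sum of $|u|$ on the (at most two) edges of $t$ lying $j$ steps from $e$. Let $\cE_j$ be the set of all edges that occur here. If $u$ is a cocycle, then $|u(e)|\le\sum_jM_ju(e)$.

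\begin{lemma}\label{lem-average}
If $j>5B$, then the edges of $\cE_j$ are special and $\|M_ju\|_\cE\le3n^{-1/q}\|u\|_{\cE_j}$. If $2\le j\le5B$, or if $j=1$ and all edges of $\cE$ are special, then $\|M_ju\|_\cE\le3(\nu/n)^{1/q}\|u\|_{\cE_j}$.
\end{lemma}
\begin{proof}
By Jensen's inequality and \eqref{eq-roots}, it suffices to show that a given edge $e'$ arises from at most $2$ pairs $(e,t)$ in the first case, and at most $8\nu$ pairs in the second. Each $t$ gives at most two choices of $e$.

If $j>5B$, both endpoints of $e'$ have $\dep_t>2B$. So $e'$ is special and determines $t$. In the second case, the edge of $t$ preceding $e'$ is special at their common vertex. This holds by hypothesis if $j=1$, and otherwise because the arc from $e$ is outward. There are at most four such edges, hence at most $4\nu$ faces $t$.
\end{proof}

For arbitrary edges the term $j=1$ needs cancellation. Let $\cE^+$ consist of the edges which lie in a face clean for some $e\in\cE$, or which are non-special at an endpoint of some $e\in\cE$. Their endpoints descend from endpoints of $e$, and lie within $\ell/2$ of $e$. Write $\cE_{\rm sp}$ for the set of special edges in $\cE$.

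\begin{lemma}\label{lem-first-step}
If $u\in\ell^q$ is balanced, then for any set $\cE$ of edges,
\[
\|u\|_\cE\le\vartheta\|u\|_{\cE^+}+\frac{2\ell}{L}\|u\|_{(\cE^+)_{\rm sp}}.
\]
In particular $\ell^{q_0}H^1(G)=0$ and $\kappa(G)\ge q_0$.
\end{lemma}
\begin{proof}
Average the identity $\delta u(t)=0$ over all clean old faces through $e$. By Lemma~\ref{lem-random}(2) we may take $n=D$ and $\nu=\ell D/m$. Lemma~\ref{lem-average} and \eqref{eq-roots} then handle the terms with $j\ge2$.

At an endpoint $v$ of $e$, the law of the next edge of $t$ differs from the uniform law on non-special edges by $o(1)$ in total variation. Both laws are pointwise at most $1/m$. The uniform average of $u$ is zero, so by H\"older's inequality this term is at most
\[
o(1)\Big(\frac1m\sum_{e'}|u(e')|^q\Big)^{1/q},
\]
where $e'$ runs over the edges non-special at $v$. There are $2m$ edges $e$ at $v$, so these terms contribute $o(1)\|u\|_{\cE^+}$ in total.

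When $q=q_0$ and $\cE$ is the set of all edges, we get $\|u\|\le(\vartheta+\frac15)\|u\|$. Now apply Lemma~\ref{lem-balanced}.
\end{proof}

\section{Fundamental solutions}\label{sec-solutions}
In this section we work in $X$, and everything depends only on the old relators. A \emph{flag} is a pair $\tau=(t,e)$, where $e$ is an edge of the face $t$. Let $o_\tau$ be the initial vertex of $e$. There are $\ell N$ orbits of flags, and all choices below are made equivariantly.

\begin{definition}
The \emph{territory} $T(\tau)$ consists of the edges whose endpoints $x$ both satisfy $d_t(o_\tau,x)\ge h$. The \emph{cost} of $\tau$ is
\[
E(\tau)=\inf\{\|f\|:\ \delta f=1_t,\ f\text{ is supported in }T(\tau)\}\in(0,\infty].
\]
Let $E=E(q)$ be the maximal cost of a flag.
\end{definition}

A finite infimum is attained, and $E(q)$ is non-increasing in $q$.

Say that a family of flags $(\tau_i)$ has \emph{multiplicity} at most $k$ if each face has an edge in at most $k$ of the sets $T(\tau_i)$. Suppose $\phi_i$ is supported in $T(\tau_i)$ for each $i$, or else on the faces with an edge in $T(\tau_i)$ for each $i$. Then
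\begin{equation}\label{eq-superpose}
\Big\|\sum c_i\phi_i\Big\|\le k\Big(\sum|c_i|^q\|\phi_i\|^q\Big)^{1/q}.
\end{equation}

For a flag $\tau=(t,e)$, let $\cS_j$ be the set of faces $t'\ne t$ with $j\ell\le d(o_\tau,t')<(j+1)\ell$.

\begin{lemma}\label{lem-families}
Let $\tau=(t,e)$ be a flag.
\begin{enumerate}
\item The flags $\tau'=(t',e')$ with $e'\subset t$ and $t'\ne t$ have multiplicity at most $2P$, and $T(\tau')$ lies within $d_t$-distance $5B$ of $o_{\tau'}$.
\item Consider the faces $t'\in\cS_j$ having a vertex $x$ with $d_t(o_\tau,x)\ge2h$. Flag each by an edge containing a vertex nearest to $o_\tau$. These flags $\tau'$ have multiplicity at most $6\ell^{1/4}$, and $T(\tau')\subset T(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If a face has an edge in $T(\tau')$, then either it is $t'$, or all its vertices $x$ satisfy $d_{t'}(o_{\tau'},x)\ge h-B$. So consider a vertex $x$ satisfying this inequality.

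(1) Fix a shortest path $\gamma$ from $t$ to $x$, starting at $y$. By Lemma~\ref{lem-depth}(2), $d_{t'}(y,o_{\tau'})\le B$. So $\gamma$ has at least $h-3B$ edges in $t'$, and it enters $t'$ within $2B$ of $o_{\tau'}\in t$. As $\gamma$ is a shortest path from $t$, it enters within its first $2B$ steps. Thus $x$ determines $t'$, and there are at most $P$ choices of $e'$. Also $d(o_{\tau'},y)\le4B$ and $d_t(y,x)\le B$.

(2) We have $d_{t'}(o_\tau,o_{\tau'})\le B+1$. So a fixed geodesic from $o_\tau$ to $x$ has at least $h/2$ edges in $t'$. These edges lie between distances $j\ell$ and $(j+2)\ell$ from $o_\tau$. Distinct faces share at most $P$ edges, so there are at most $5\ell/h$ such faces $t'$. Finally, $d_t(o_\tau,x)\ge2h-3B\ge h$ by \eqref{eq-mono}.
\end{proof}

Let $I$ be a non-empty set of edges of $t$. Let $f^I$ equal $\pm1/|I|$ on $I$ and zero elsewhere, with signs chosen so that $\delta f^I(t)=1$. Then
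\begin{equation}\label{eq-spread}
\delta f^I=1_t+\frac1{|I|}\sum_{e'\in I}\ \sum_{t'\supset e',\,t'\ne t}\pm1_{t'}.
\end{equation}
If $E<\infty$, we can cancel the extra terms using solutions for the flags $(t',e')$. By Lemma~\ref{lem-families}(1), this gives a solution of $\delta f=1_t$ supported within $d_t$-distance $5B$ of $I$. If $I$ is at distance at least $\ell/10$ from $o_\tau$, we conclude that
\begin{equation}\label{eq-recursion}
E(\tau)\le\frac1{|I|}\Big(2+2P\Big(\sum_{e'\in I}\sum_{t'\supset e'}E(t',e')^q\Big)^{1/q}\Big).
\end{equation}

\begin{lemma}\label{lem-neumann}
Let $q\ge1$ be arbitrary. Suppose that for each $\tau=(t,e)$ there is a finitely supported $f^0_\tau$, with support in $T(\tau)$, such that $\delta f_\tau^0=1_t+\sum_ic_i1_{t_i}$. Suppose the $t_i$ carry flags $\tau_i$ with $T(\tau_i)\subset T(\tau)$, of multiplicity at most $k$, where $k\|(c_i)\|\le\frac12$. Then $E(q)<\infty$, and each flag has a solution which decays exponentially with the distance from $o_\tau$.
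\end{lemma}
\begin{proof}
By \eqref{eq-superpose}, the equations $f_\tau=f_\tau^0-\sum c_if_{\tau_i}$ are solved by a Neumann series, among families supported in the territories. The $n$th term has norm $O(2^{-n})$ and is supported within distance $O(n+1)$ of $o_\tau$, which gives the decay. The errors $g_\tau=\delta f_\tau-1_t$ satisfy $g_\tau=-\sum c_ig_{\tau_i}$. So they vanish, by \eqref{eq-superpose} again.
\end{proof}

We use the following description of conformal dimension.

\begin{theorem}[{Bourdon--Kleiner \cite[Theorem 0.3]{BK15}}]\label{thm-BK}
Let $H$ be a one-ended hyperbolic group. Consider the functions $F:H\to\R$ with $dF\in\ell^q$ which extend continuously to $\partial H$. Then $\Confdim\partial H$ is the infimum of the $q\ge1$ for which these functions separate the points of $\partial H$. In particular, $\kappa(H)\le\Confdim\partial H$.
\end{theorem}

This applies to $G$, since a group with more than one end has $\ell^qH^1\ne0$ for all $q$. We can now choose the exponent at which to work.

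\begin{proposition}\label{prop-exponent}
There exists $q\in(q_0,q_1]$ with $\ell\le E(q)<\infty$ and $\Confdim\partial G<q$.
\end{proposition}
\begin{proof}
First, $E(q_1)<\infty$. Indeed, let $I$ consist of all edges of $t$ at distance at least $\ell/10$ from $o_\tau$, so that $|I|\ge\ell/2$. Apply Lemma~\ref{lem-neumann} to \eqref{eq-spread}, noting that
\[
k\|(c_i)\|\le2P\cdot\tfrac2\ell\,(2\ell^2D)^{1/q}\le 8PL/\ell<\tfrac12 .
\]

Second, suppose $E(q)<\infty$. Using \eqref{eq-spread}, find a solution $f\in\ell^q$ of $\delta f=1_t$ supported where $d_t(o_\tau,\cdot)\ge2h$. Truncate it to the ball of radius $n\ell$ about $o_\tau$. The resulting error is supported on $\cS_{n-1}\cup\cS_n$, and its norm tends to $0$ as $n\to\infty$. By Lemma~\ref{lem-families}(2), the hypothesis of Lemma~\ref{lem-neumann} holds with strict inequality for large $n$. The sums involved are finite, so it also holds at all nearby exponents. Thus finiteness of $E$ is an open condition, and it implies the existence of exponentially decaying solutions.

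Third, still assuming $E(q)<\infty$, let $\gamma$ be a bi-infinite geodesic and let $e$ be an edge of $\gamma$. In each face $t\supset e$, choose an edge at distance at least $\ell/5$ from the arc $\gamma\cap t$. Taking $I$ to be this edge gives an exponentially decaying solution $f_t\in\ell^q$ of $\delta f_t=1_t$. It vanishes on $\gamma$, since $\gamma$ lies within $d_t$-distance $B$ of $\gamma\cap t$. With suitable signs, $1_e-\sum_t\pm f_t$ is a cocycle $dF$. The function $F$ takes two different constant values on the two halves of $\gamma$, and it extends continuously to $\partial G$ because $dF$ decays exponentially. Hence $\ell^qH^1(G)\ne0$, and $\Confdim\partial G\le q$ by Theorem~\ref{thm-BK}. In particular, $E(q_0)=\infty$ by Lemma~\ref{lem-first-step}.

Let $q_*=\inf\{q\ge q_0:E(q)<\infty\}$. We have shown that $E(q_*)=\infty$, that $q_*<q_1$, and that $\Confdim\partial G\le q_*$. If $E(q)\le\ell$ for all $q\in(q_*,q_1]$, then pointwise limits of solutions would give $E(q_*)\le\ell$. So some $q\in(q_*,q_1]$ has $\ell<E(q)<\infty$.
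\end{proof}

Fix this $q$ for the rest of the paper. We next show that flags of nearly maximal cost are easily reached from every edge. Put $\lambda_1=1/(21B)$ and $\lambda=\lambda_1^2$. Call a flag \emph{expensive} if its cost is at least $\lambda E$. Call an edge \emph{heavy} if it belongs to at least $\lambda^qD$ expensive flags. Heaviness depends only on the label of the edge.

\begin{lemma}\label{lem-heavy}
Every edge lies in at least $\lambda^{2q}D$ faces all of whose other edges are heavy.
\end{lemma}
\begin{proof}
For $\mu\in\{\lambda_1,\lambda\}$, say that an edge is \emph{$\mu$-heavy} if it belongs to at least $\mu^qD$ flags of cost at least $\mu E$. If $e'$ is not $\mu$-heavy, then
\[
\sum_{t'\supset e'}E(t',e')^q\le3\ell D\mu^qE^q.
\]
Suppose $\tau=(t,e)$, and fewer than $\ell/2$ edges of $t$ are $\mu$-heavy. Then we can apply \eqref{eq-recursion} to a set $I$ of at least $\ell/4$ edges that are not $\mu$-heavy. Since $L\le10\ell$ and $E\ge\ell$, we get
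\[
E(\tau)\le\tfrac4\ell(2+4PL\mu E)\le20B\mu E.
\]

Taking $\mu=\lambda_1$ and a flag of cost $E$, we see that some $\lambda_1$-heavy edge exists. Let $s$ be its label. It belongs to at least $\lambda_1^qD$ flags of cost at least $\lambda_1E>20B\lambda E$. Each of the corresponding faces therefore has at least $\ell/2$ heavy edges.

Let $S_0$ be the set of labels of heavy edges, and let $\sigma=|S_0|/m$. By Lemma~\ref{lem-random}(4),
\[
\lambda_1^qD/\ell\le C_\ell D\sigma^{\ell/3}+3m.
\]
By \eqref{eq-roots} the term $3m$ is negligible, so $\sigma^\ell\ge c_\ell\lambda_1^{3q}$. The other half of Lemma~\ref{lem-random}(4) now gives each edge at least $c_\ell\lambda_1^{3q}D-12m\ge\lambda_1^{4q}D$ faces of the required kind.
\end{proof}

\section{Adding relators}\label{sec-adding}
We now move to $X'$. Its edges and old flags are called heavy or expensive if the corresponding ones in $X$ are.

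For a flag $\tau=(t,e)$ in either complex, define a cutoff function on edges by
\[
\chi_\tau(e')=\min\Big(1,\max\Big(0,\frac{d_t(o_\tau,x)-2h}{h}\Big)\Big),
\]
where $x$ is the initial vertex of $e'$. For a cocycle $u$, let $U(\tau)=\delta(\chi_\tau u)(t)$. This is a smoothed sum of $u$ along the part of $t$ away from $e$.

In $X'$, let $W(\tau)$ be the set of vertices $x$ such that
\[
d_t(o_\tau,x)\ge3h/2\qquad\text{and}\qquad d_{t'}(o_\tau,x)\le2B\ \text{ for every new face }t'.
\]
Let $W_j(\tau)$ be the part of $W(\tau)$ where $j\ell\le d(o_\tau,x)\le(j+2)\ell$. Our key proposition says that expensive flags remain expensive in $X'$, even if we ignore everything lying behind new faces.

\begin{proposition}\label{prop-transplant}
Outside an event of probability at most $m^{-3A}$, every cocycle $u\in\ell^q$ on $X'$ and every expensive flag $\tau$ satisfy
\[
|U(\tau)|\le\frac C\ell\|u\|_{W(\tau)}+C\ell^{1/2}\sum_{j\ge0}2^{-j}\|u\|_{W_j(\tau)}.
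\]
\end{proposition}
\begin{proof}
Fix the old relators, and an expensive flag $\tau=(t,e)$ in $X$. Let $f$ be finitely supported, on edges having an endpoint $x$ with $d_t(o_\tau,x)\ge2h$. Cancel the values of $\delta f$ away from $t$ by means of Lemma~\ref{lem-families}(2). What remains is supported in $T(\tau)$ and has coboundary $\delta f(t)1_t$. Therefore
\[
E(\tau)\,|\delta f(t)|\le\|f\|+6\ell^{1/4}E\sum_j\|\delta f\|_{\cS_j}.
\]
Recall that $E(\tau)\ge\lambda E\ge\lambda\ell$. By the Hahn--Banach theorem there are functions $b$ on edges and $z$ on faces other than $t$ such that, for all these $f$,
\begin{equation}\label{eq-certificate}
\delta f(t)=\langle b,f\rangle+\langle z,\delta f\rangle,\qquad
\|b\|_{\ell^{q'}}\le C/\ell,\qquad \|z\|_{\ell^{q'}(\cS_j)}\le C\ell^{1/4}\ \text{ for all }j.
\end{equation}
Choose $b$ and $z$, and a geodesic from $o_\tau$ to each vertex of $X$, depending only on the old relators.

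Now reveal the new relators. Let $Y$ be the set of vertices whose chosen geodesic shares no subword of length $B$ with a new cyclic relator or its inverse. Call a face \emph{hit} if it has a vertex outside $Y$. Put $J=\lceil\ell^{5q}\rceil$, so $J\le2m^{10A}$. A face in $\cS_0\cup\dots\cup\cS_J$ is hit with probability at most $C_\ell JN'm^{-B}$. So the sum of $|z|^{q'}$ over the hit faces in this range has expectation at most $C_\ell J^2N'm^{-B}$. Recall that $B=60A$ and that there are $\ell N$ orbits of flags. By Markov's inequality, outside an event of probability $m^{-3A}$ we have, for every expensive $\tau$,
\begin{equation}\label{eq-hit}
\|z\|_{\ell^{q'}(\text{hit faces in }\cS_0\cup\dots\cup\cS_J)}\le1/m .
\end{equation}

Let $\gamma$ be the chosen geodesic to $x\in Y$. Apply Lemma~\ref{lem-bigon} in $X'$ to $\pi\gamma$ and any geodesic with the same endpoints. All faces of the diagram are old, so the two words are equal in $G$. Hence $\pi\gamma$ is a geodesic, and $\pi$ is injective on $Y$. By Lemma~\ref{lem-depth}(1), if $x\in Y$ and $d_t(o_\tau,x)\ge2h-B$ then $\pi x\in W(\pi\tau)$. Also $t$ is not hit, by convexity and Lemma~\ref{lem-random}(1). By translation it suffices to treat the flag $\pi\tau$. We write $W$ and $W_j$ for $W(\pi\tau)$ and $W_j(\pi\tau)$.

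Let $\tilde u=\pi^*u$. For an integer $1\le n\le J$, let $f$ equal $\chi_\tau\tilde u$ on edges whose endpoints are both in $Y$ and within $n\ell$ of $o_\tau$, and zero elsewhere. Then $\delta f(t)=U(\pi\tau)$ and $\|f\|\le\|u\|_W$. By the pigeonhole principle, choose $n$ so that the part of $f$ at distance at least $(n-1)\ell$ from $o_\tau$ has norm at most $2\ell^{-5}\|u\|_W$.

We substitute $f$ into \eqref{eq-certificate}. The term $\langle b,f\rangle$ is at most $(C/\ell)\|u\|_W$. Since $\|\delta\phi\|\le20\ell^2\|\phi\|$ for all $\phi$, the hit faces contribute at most $\|u\|_W/\ell$ to $\langle z,\delta f\rangle$, by \eqref{eq-hit}. So do the faces that cross the sphere of radius $n\ell$, by the choice of $n$.

Any other face $t'\in\cS_j$ with $\delta f(t')\ne0$ has its vertices in $Y\cap\pi^{-1}(W_j)$. As $\delta\tilde u(t')=0$, Lemma~\ref{lem-depth}(2) gives
\[
|\delta f(t')|\le\frac{2B}h\,2^{-j}\sum_{e'\subset t'}|\tilde u(e')|.
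\]
At most $4B$ edges of $t'$ have $d_{t'}(o_\tau,\cdot)\le2B$ at both endpoints, and each edge lies in at most $2\ell D$ faces. On the other hand, by Lemma~\ref{lem-clean}(1) with base point $o_\tau$, each edge is among the remaining edges of at most two faces $t'$. So the sums $\sum_{e'\subset t'}|\tilde u(e')|$, as a function of these $t'$, have norm at most
\[
(8BL+2\ell)\|u\|_{W_j}\le C\ell\|u\|_{W_j}.
\]
These faces therefore contribute at most $C\ell^{1/4}\,h^{-1}\,2^{-j}\,\ell\,\|u\|_{W_j}=C\ell^{1/2}2^{-j}\|u\|_{W_j}$.
\end{proof}

Assume that the conclusion of Proposition~\ref{prop-transplant} holds. Fix a base point $o\in X'$ and a balanced cocycle $u\in\ell^q$. Our aim is to show that $u=0$.

Let $\fF$ be the set of expensive flags $\tau=(t,e)$ with $t$ clean for $e$. For $\tau\in\fF$ put $\Omega(\tau)=\{x:\dep_t(x)\ge h\}$. Since $|U(\tau)|\le\ell\|u\|_{\Omega(\tau)}$, there is a least $\Psi\in[0,\ell]$ with
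\[
|U(\tau)|\le\Psi\|u\|_{\Omega(\tau)}\qquad\text{for all }\tau\in\fF.
\]

For a set $V$ of vertices, let $V^\uparrow$ be the set of its descendants. Let $V^r$ be the set of vertices that descend from some $x\in V$ and are within distance $r$ of that $x$. Let $\fF(V)$ consist of the flags in $\fF$ whose edge has both endpoints in $V$.

\begin{lemma}\label{lem-round}
For any set $V$ of vertices,
\[
\|u\|_V\le\frac12\|u\|_{V^{3\ell}}+\frac C\ell\Big(\sum_{\tau\in\fF(V^{2\ell})}|U(\tau)|^q\Big)^{1/q}.
\]
\end{lemma}
\begin{proof}
We average three times. Let $\cE'$ be the set of special edges in $V^\ell$, and let $\cE''$ be the set of special heavy edges in $V^{2\ell}$. Since $L\ge\ell/2B$, Lemma~\ref{lem-first-step} gives
\[
\|u\|_V\le\vartheta\|u\|_{V^\ell}+C\|u\|_{\cE'}.
\]

For $e\in\cE'$, use the clean faces among those given by Lemma~\ref{lem-heavy}. At most $4\ell D/m$ old faces through $e$ are not clean, so Lemma~\ref{lem-average} applies with $n=\lambda^{2q}D/2$ and $\nu=\ell D/m$. It gives
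\[
\|u\|_{\cE'}\le\vartheta\|u\|_{V^{2\ell}}+C\|u\|_{\cE''}.
\]

For $e\in\cE''$, use the faces $t$ with $(t,e)\in\fF$. There are at least $n=\lambda^qD/2$ of them. Since $\delta u(t)=0$, the value $|u(e)|$ is at most the average of $|U(t,e)|$ plus $\sum_{j\le3h+2}M_ju(e)$. By Jensen's inequality and Lemma~\ref{lem-average},
\[
\|u\|_{\cE''}\le\frac C\ell\Big(\sum_{\tau\in\fF(V^{2\ell})}|U(\tau)|^q\Big)^{1/q}+\Big(\vartheta+\frac{Ch}{\ell}\Big)\|u\|_{V^{3\ell}}.
\]
Combine the three inequalities.
\end{proof}

\begin{lemma}\label{lem-thin}
Let $Z$ be a set of vertices closed under taking ancestors. If $V$ is disjoint from $Z$ and lies within distance $5\ell$ of $Z$, then
\[
\|u\|_V\le\frac C\ell\,\Psi\,\|u\|_{V^\uparrow}.
\]
\end{lemma}
\begin{proof}
For $\tau\in\fF(V^r)$ we have $\Omega(\tau)\subset V^\uparrow$, by Lemma~\ref{lem-clean}(2). We claim that a vertex $x$ lies in at most $\ell(r+8\ell)$ of these sets $\Omega(\tau)$.

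Fix a geodesic from $o$ to $x$. For each such $\tau=(t,e)$ it has at least $h-B$ edges in $t$, so its point of entry into $t$ determines $t$. Suppose two such faces $t_1,t_2$ have entry points with $|y_2|-|y_1|>r+7\ell$. There is a vertex $y\in Z$ within $r+6\ell$ of $y_2$, and a geodesic from $y_2$ to $y$ misses $t_1$. So
\[
\dep_{t_1}(y)\ge\dep_{t_1}(y_2)-B\ge h-3B>B.
\]
By Lemma~\ref{lem-clean}(2), $y$ descends from a vertex of $V$. This is impossible, as $Z$ is closed under taking ancestors. Each face carries $\ell$ flags, so the claim follows.

Now iterate Lemma~\ref{lem-round}. As $u\in\ell^q$, the remainder tends to zero, and
\[
\|u\|_V\le\frac C\ell\sum_{n\ge0}2^{-n}\big(\ell^2(3n+10)\big)^{1/q}\,\Psi\,\|u\|_{V^\uparrow}\le\frac C\ell\,\Psi\,\|u\|_{V^\uparrow}.\qedhere
\]
\end{proof}

The next lemma is the place where we use the presence of the new faces.

\begin{lemma}\label{lem-renewal}
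For $\tau\in\fF$ and $j\ge0$,
\[
\|u\|_{W_j(\tau)}\le\frac C\ell\,\Psi\,\|u\|_{\Omega(\tau)}\qquad\text{and}\qquad\|u\|_{W(\tau)}\le C\,\Psi\,\|u\|_{\Omega(\tau)}.
\]
\end{lemma}
\begin{proof}
Let $\tau=(t,e)$ and $V=W(\tau)^\uparrow$. Since $\dep_t(o_\tau)\le2B$, \eqref{eq-mono} gives $V\subset\Omega(\tau)$. A geodesic from $o$ to $x\in\Omega(\tau)$ enters $t$ within $3B+1$ of $o_\tau$, and then has at least $h-B$ edges in $t$. Hence $|x|>|o_\tau|$, and $|x|$ differs from $|o_\tau|+d(o_\tau,x)$ by at most $\ell$. So the first inequality follows from Lemma~\ref{lem-thin}, with $Z$ a ball about $o$.

For the second, \emph{mark} each vertex $y$ which lies on a new face $t'$ with $d(o,t')>|o_\tau|$ and $\dep_{t'}(y)\ge6B$. Let $Z$ be the set of vertices with no marked ancestor. For such a face $t'$ we have $d_{t'}(o,o_\tau)\le B$. So by \eqref{eq-mono}, any descendant $x$ of $y$ has $d_{t'}(o_\tau,x)\ge3B$. Thus $W(\tau)\subset Z$.

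Among the edges with both endpoints in $V$, let $\cE$ consist of those with an endpoint in $Z$. Let $\cE'$ consist of those whose endpoints are both outside $Z$ but within $\ell$ of $Z$. Then $\cE^+\subset\cE\cup\cE'$, so Lemma~\ref{lem-first-step} gives
\[
\|u\|_\cE\le\vartheta\|u\|_\cE+C\|u\|_{\cE_{\rm sp}}+C\|u\|_{\cE'}.
\]

For each edge of $\cE_{\rm sp}$, average over the clean \emph{new} faces through it. By Lemma~\ref{lem-random}(3), Lemma~\ref{lem-average} applies with $n=D'$ and $\nu=\ell\log m$, and $(\nu/n)^{1/q}\le\vartheta$ by \eqref{eq-roots}. These faces have their vertices in $V$, so they are further from $o$ than $o_\tau$ is. Hence their edges more than $9B$ steps from the given edge have marked endpoints, and lie in $\cE'$. Therefore
\[
\|u\|_{\cE_{\rm sp}}\le\vartheta\|u\|_\cE+C\ell\|u\|_{\cE'}.
\]
Together these give $\|u\|_{W(\tau)}\le\|u\|_\cE\le C\ell\|u\|_{\cE'}$. Finally, apply Lemma~\ref{lem-thin} to the set of endpoints of $\cE'$.
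\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-monotone}]
The conclusions of Lemma~\ref{lem-random} and Proposition~\ref{prop-transplant} both hold with probability at least $1-m^{-2A}$. By that proposition and Lemma~\ref{lem-renewal}, every $\tau\in\fF$ satisfies
\[
|U(\tau)|\le C\ell^{-1/2}\,\Psi\,\|u\|_{\Omega(\tau)}.
\]
For large $\ell$ this gives $\Psi\le\Psi/2$, so $\Psi=0$. Lemma~\ref{lem-round}, with $V$ the set of all vertices, now shows that $u=0$.

By Lemma~\ref{lem-balanced}, $\ell^rH^1(G')=0$ for all $1\le r\le q$. In particular $G'$ is one-ended. Together with Lemma~\ref{lem-first-step}, Theorem~\ref{thm-BK} and Proposition~\ref{prop-exponent}, this gives
\[
q_0\le\kappa(G)\le\Confdim\partial G<q\le\kappa(G')\le\Confdim\partial G'.
\]
Since $q\le q_1$, the numerical bounds hold as well.
\end{proof}

\section{Quasi-isometry classes}\label{sec-qi}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
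Choose $0<\epsilon<\min(1,\alpha-2)$ and an integer $A>\beta$. With probability at least $1-m^{-A}$, the conclusion of Theorem~\ref{thm-monotone} holds simultaneously for all integers $N\in[m^{2+\epsilon},m^A]$. On this event, $\kappa(G_N)$ is strictly increasing along each residue class modulo $N'$ in this interval. So $\kappa(G_N)=\kappa(H)$ for at most $N'$ of these values of $N$.

Let $\mathbf N$ be independent of the words $r_i$, and distributed as the number of relators in $\cM(m,\ell,p)$. It is binomial, with mean and variance $(1+o(1))2^\ell pm^\ell$. Hence it lies in $[m^{2+\epsilon},m^A]$ with probability $1-O(m^{-2})$, and it takes any given value with probability $O(m^{-\alpha/2})$.

The words $r_1,\dots,r_{m^A}$ are distinct with probability at least $1-m^{2A-\ell}$, and conditioned on this the first $N$ of them form a uniformly random set. So the law of $G_{\mathbf N}$ is within $O(m^{-2})$ of $\cM(m,\ell,p)$ in total variation. Therefore, for $G\in\cM(m,\ell,p)$,
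\[
\mathbb P\big(\kappa(G)=\kappa(H)\big)=O\big(N'm^{-\alpha/2}+m^{-2}\big)=O(m^{-\epsilon/4}),
\]
uniformly in $H$. Since $\kappa$ is a quasi-isometry invariant, the first claim follows. For the second, condition on one of the two groups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-boundary}]
Both boundaries are a.a.s.\ Menger sponges, by \cite[Corollary 1.4]{CM}. Theorem~\ref{thm-monotone} also shows that $\Confdim\partial G_N<\Confdim\partial G_{N+N'}$. So the proof above applies with conformal dimension, a quasisymmetry invariant, in place of $\kappa$.
\end{proof}

\begin{thebibliography}{ARD20}

\bibitem[ARD20]{ARD}
C.~J. Ashcroft and C.~M. Roney-Dougal.
\newblock On random presentations with fixed relator length.
\newblock {\em Comm. Algebra}, 48(5):1904--1918, 2020.

\bibitem[BK13]{BK13}
M.~Bourdon and B.~Kleiner.
\newblock Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups.
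\newblock {\em Groups Geom. Dyn.}, 7(1):39--107, 2013.

\bibitem[BK15]{BK15}
M.~Bourdon and B.~Kleiner.
\newblock Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces.
\newblock {\em Groups Geom. Dyn.}, 9(2):435--478, 2015.

\bibitem[Bou97]{Bou}
M.~Bourdon.
\newblock Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow.
\newblock {\em Geom. Funct. Anal.}, 7(2):245--268, 1997.

\bibitem[BP03]{BP}
M.~Bourdon and H.~Pajot.
\newblock Cohomologie $\ell_p$ et espaces de Besov.
\newblock {\em J. Reine Angew. Math.}, 558:85--108, 2003.

\bibitem[CM25]{CM}
E.~Clement and J.~M. Mackay.
\newblock Property FA for random $\ell$-gonal groups.
\newblock arXiv preprint, 2025.

\bibitem[DM19]{DM}
C.~Dru\c{t}u and J.~M. Mackay.
\newblock Random groups, random graphs and eigenvalues of $p$-Laplacians.
\newblock {\em Adv. Math.}, 341:188--254, 2019.

\bibitem[DOP00]{DOP}
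F.~Dal'bo, J.-P. Otal, and M.~Peign\'e.
\newblock S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis.
\newblock {\em Israel J. Math.}, 118:109--124, 2000.

\bibitem[Erd45]{Erd}
P.~Erd\H{o}s.
\newblock On a lemma of Littlewood and Offord.
\newblock {\em Bull. Amer. Math. Soc.}, 51:898--902, 1945.

\bibitem[Fro22]{Fro}
J.~Frost.
\newblock Round trees and conformal dimension in random groups: low density to high density.
\newblock arXiv preprint, 2022.

\bibitem[Gro93]{Gro}
M.~Gromov.
\newblock Asymptotic invariants of infinite groups.
\newblock In {\em Geometric group theory, Vol.~2}, London Math. Soc. Lecture Note Ser. 182. Cambridge Univ. Press, 1993.

\bibitem[Mac12]{Mac12}
J.~M. Mackay.
\newblock Conformal dimension and random groups.
\newblock {\em Geom. Funct. Anal.}, 22(1):213--239, 2012.

\bibitem[Mac16]{Mac16}
J.~M. Mackay.
\newblock Conformal dimension via subcomplexes for small cancellation and random groups.
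\newblock {\em Math. Ann.}, 364:937--982, 2016.

\bibitem[MW02]{MW}
J.~P. McCammond and D.~T. Wise.
\newblock Fans and ladders in small cancellation theory.
\newblock {\em Proc. London Math. Soc.}, 84(3):599--644, 2002.

\bibitem[Oll05]{Oll}
Y.~Ollivier.
\newblock {\em A January 2005 invitation to random groups}.
\newblock Ensaios Matem\'aticos 10. Sociedade Brasileira de Matem\'atica, 2005.

\bibitem[OO26]{OO}
D.~Orlef and T.~Odrzyg\'o\'zd\'z.
\newblock Random groups in the square model have property (T) at densities over $\frac5{12}$.
\newblock arXiv:2609.24037, 2026.

\bibitem[Opp21]{Opp}
I.~Oppenheim.
\newblock Banach \.Zuk's criterion for partite complexes with application to random groups.
\newblock arXiv preprint, 2021.

\bibitem[Str90]{Str}
R.~Strebel.
\newblock Small cancellation groups.
\newblock Appendix to {\em Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Progr. Math. 83. Birkh\"auser, 1990.

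\bibitem[Wis04]{Wis}
D.~T. Wise.
\newblock Cubulating small cancellation groups.
\newblock {\em Geom. Funct. Anal.}, 14(1):150--214, 2004.

\end{thebibliography}

\end{document}
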